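\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ap}{ap}

\begin{document}

\title{A short proof of second order rectifiability of varifolds of locally
bounded first variation}
\author{Claude}
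\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A short proof is given of Menne's theorem that an integral varifold of locally
bounded first variation is carried by countably many submanifolds of class $2$
which have almost everywhere the same mean curvature as the varifold. The
submanifolds are found in the singular set of a convex function obtained by
optimal transport. This part of the argument applies to all rectifiable
varifolds of locally bounded first variation. Brakke's perpendicularity
theorem is reproved along the way.
\end{abstract}

\section*{Introduction}

\paragraph{Overview}
This paper contains a new proof of the main theorem of Menne \cite{Men13}.
From the theory of varifolds it takes only the definitions and the existence
of approximate tangent planes. Besides basic measure theory, it relies on two
classical facts about convex functions, both stated in \ref{classical}: their
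second order differentiability almost everywhere, and Brenier's solution of
the Monge--Amp\`ere equation. It uses no multiple valued functions, no
elliptic regularity theory, no compactness theorem for varifolds, and no
previously known decay estimate or isoperimetric inequality.

\paragraph{The results and their relation to earlier work}
Throughout, $m$ and $n$ are integers with $1\le m<n$. The notation is
explained in Section \ref{sec:notation}. The theorem to be proven is
\cite[Theorem 1]{Men13}.

\begin{introtheorem}[Menne; see \ref{thm:main}]\label{ithm:menne}
Suppose $V$ is an $m$ dimensional integral varifold in an open set
$U\subset\R^n$ for which $\|\delta V\|$ is a Radon measure.

Then $\|V\|$ almost all of $U$ is covered by countably many $m$ dimensional
submanifolds $M$ of $\R^n$ of class $2$, and for each of them
\[
 \h(V;z)=\h(M;z)\quad\text{at $\|V\|$ almost every $z\in U\cap M$}.
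\]
\end{introtheorem}

The original proof starts from the decay of the tilt-excess established by
Brakke \cite[5.7]{Bra78} and Menne \cite{Men12}. It approximates the varifold
by multiple valued Lipschitzian functions and applies to their averages a
differentiability criterion derived from the $\mathbf L_p$ theory of elliptic
systems. No other proof of the full statement seems to have appeared.

Earlier, Sch\"atzle \cite{Sch04} had treated codimension one with mean
curvature in $\mathbf L_p$, where $p>m$ and $p\ge2$. In \cite{Sch09} he proved
the equality of the mean curvatures for $p=2$ in any codimension. Santilli
\cite{San21} obtained the covering for bounded mean curvature and real
densities with a positive lower bound. He showed that almost every point of
the support is touched by balls from $n-m$ independent directions, and such
points form a second order rectifiable set by Menne and Santilli \cite{MS19}.
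Under the hypotheses of Theorem \ref{ithm:menne} the support may be all of
$U$, so that no touching balls exist. Their role is played below by the
subgradients of a convex function constructed from the measure $\|V\|$.

Integrality is used only in the last lines of the proof. What precedes them
gives the following more general result, which appears to be new.

\begin{introtheorem}[see \ref{cor:cover} and \ref{thm:main}]\label{ithm:rect}
Suppose $V$ is an $m$ dimensional rectifiable varifold in an open set
$U\subset\R^n$ for which $\|\delta V\|$ is a Radon measure, and
$\theta=\boldsymbol\Theta^m(\|V\|,\cdot)$.

Then $\|V\|$ almost all of $U$ is covered by countably many $m$ dimensional
submanifolds of $\R^n$ of class $2$. If $\theta\ge1$ holds $\|V\|$ almost
everywhere, then every $m$ dimensional submanifold $M$ of class $2$ satisfies
\[
 \h(V;z)=\h(M;z)+\theta(z)^{-1}\ap\nabla\theta(z)
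 \quad\text{at $\|V\|$ almost every $z\in U\cap M$}.
\]
\end{introtheorem}

Several ingredients of the proof come from elsewhere. The structure of the
singular sets of convex functions is due to Zaj\'\i\v cek \cite{Zaj79} and
Alberti \cite{Alb94}. Pairing a positive semidefinite tensor of controlled
divergence with the Hessian of a Brenier potential is the idea behind Serre's
inequality \cite{Ser18}. Optimal transport was applied to the Michael--Simon
inequality by Castillon \cite{Cas10} and by Brendle and Eichmair \cite{BE23}.

The closest works are those of Tsiamis \cite{Tsi26} and Santilli \cite{San26}.
They extend the method of \cite{BE23} to varifolds and, like the present
paper, test the first variation with gradients of convex potentials. In both,
second order rectifiability is an input, either assumed or quoted from
\cite{Men13}. The main observation here is that it can instead be deduced from
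the transport problem. Moreover, for $m\ge2$, the estimates in
\ref{lemma:decay} and the identity in \ref{lemma:normal} are in substance
contained in \cite{San26}, see \ref{remark:santilli}. They are proven in full
below.

\paragraph{Outline of the proofs}
After localising, one spreads $\|V\|$ out at scale $r$, transports the result
onto the unit ball, and mollifies the potential at the same scale. This gives
a convex function $v$ with $|\nabla v|\le1$ whose Hessian is at most of order
$r^{-1}$. At points of positive density its determinant is at least of order
$r^{m-n}$. Testing $\delta V$ with $\nabla v$ shows that the $m$ smallest
eigenvalues of the Hessian are bounded on average. The other $n-m$ must
therefore be of order $r^{-1}$. As $r\to0+$, one obtains a convex function
whose subdifferential has dimension at least $n-m$ at $\|V\|$ almost every
point, and the covering follows. The same computation yields a Sobolev
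inequality.

To compare the mean curvatures, one takes a function $f$ of class $2$
vanishing on $M$. The Sobolev inequality gives a reverse H\"older inequality
for $f$. Near a typical point of $M$ the set where $f\neq0$ has density zero,
so the mean of $|f|$ on balls of radius $r$ is $o(r^2)$ and that of its
tangential gradient is $o(r)$. This determines the normal part of
$\h(V;\cdot)$. The tangential part is read off from the computation behind the
monotonicity identity, carried out with a moving centre.

\paragraph{Organisation of the paper}
Section \ref{sec:notation} collects notation and standard facts. The covering
is constructed in Section \ref{sec:convex}, and the mean curvatures are
compared in Section \ref{sec:locality}.

\section{Notation}\label{sec:notation}

The terminology is that of Federer \cite{Fed69} and Allard \cite{All72}. In
particular, $\B(a,r)$ is a closed ball, $\boldsymbol\alpha(k)$ is the volume
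of the unit ball in $\R^k$, $\Tan(Z,a)$ is the tangent cone of a set $Z$, and
$\bullet$ denotes the inner product of vectors and of matrices. A plane $T$ is
identified with the orthogonal projection onto it, and $T^\perp=\mathbf1-T$.
The gradient and the Hessian of $f$ are written $\nabla f$ and $\nabla^2f$.

If $M$ is a submanifold of class $2$, its mean curvature vector $\h(M;a)$ is
normal to $M$ at $a$, and every function $f$ of class $2$ vanishing on $M$
satisfies
\begin{equation}\label{eq:hM}
 \Tan(M,a)\bullet\nabla^2f(a)=-\h(M;a)\bullet\nabla f(a).
\end{equation}
For a convex function $u:\R^n\to\R$, the subdifferential $\partial u(z)$ is
the convex set of all $\xi$ such that $u(w)\ge u(z)+\xi\bullet(w-z)$ for
$w\in\R^n$, and
\[
 \Sigma(u)=\{z:\dim\partial u(z)\ge n-m\}.
\]

\begin{miniremark}\label{situation}
Suppose $U\subset\R^n$ is open, $V$ is an $m$ dimensional rectifiable varifold
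in $U$, and $\|\delta V\|$ is a Radon measure. Abbreviate
\[
 \mu=\|V\|,\qquad\theta(z)=\boldsymbol\Theta^m(\mu,z),\qquad
 S(z)=\Tan^m(\mu,z).
\]
Thus $\mu$ vanishes on $\Haus^m$ null sets, $0<\theta<\infty$ holds $\mu$
almost everywhere, and $V$ is integral if and only if $\theta$ is $\mu$ almost
everywhere an integer. The first variation is the vector valued Radon measure
with
\[
 (\delta V)(g)=\int S\bullet Dg\ud\mu
\]
for $g:U\to\R^n$ of class $1$ with compact support. Its absolutely continuous
part with respect to $\mu$ has density $-\h(V;\cdot)$.

A vector $w\in S(a)$ is the approximate gradient $\ap\nabla\theta(a)$ if
\[
 \theta(b)=\theta(a)+w\bullet(b-a)+o(|b-a|)
\]
as $b\to a$ within some set $K$ with $\mu(\B(a,r)\setminus K)=o(r^m)$.
\end{miniremark}

\begin{miniremark}\label{facts}
In the situation of \ref{situation}, the existence of approximate tangent
planes and the differentiation theory of Radon measures (see
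\cite[3.5, 4.3]{All72} and \cite[2.8.18, 2.9]{Fed69}) give the following two
facts.
\begin{enumerate}
\item\label{facts:blowup}
For $\mu$ almost all $a$ one has $(\mu+\|\delta V\|)(\B(a,r))=O(r^m)$ and,
with $T=S(a)$,
\begin{align*}
 r^{-m}\int\varphi((z-a)/r)\ud\mu z&\to\theta(a)\int_T\varphi\ud\Haus^m,\\
 r^{-m}(\delta V)_z\big(g((z-a)/r)\big)
 &\to-\theta(a)\,\h(V;a)\bullet\int_Tg\ud\Haus^m
\end{align*}
as $r\to0+$, for all continuous $\varphi:\R^n\to\R$ and $g:\R^n\to\R^n$ with
compact support. By the Arzel\`a--Ascoli theorem, the convergence is uniform
on families of test functions with uniformly bounded supports and Lipschitz
constants.
\item\label{facts:density}
If $Z\subset U$ is a Borel set, then $\mu$ almost all $a\in Z$ satisfy
\[
 (\mu+\|\delta V\|)(\B(a,r)\setminus Z)=o(r^m),
\]
and hence $S(a)\subset\Tan(Z,a)$ by (\ref{facts:blowup}). In particular,
$S(a)=\Tan(M,a)$ at $\mu$ almost all points of an $m$ dimensional submanifold
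$M$.
\end{enumerate}
\end{miniremark}

\section{Second order rectifiability by means of convex functions}
\label{sec:convex}

This section leads to \ref{cor:cover}, which contains the covering asserted in
Theorems \ref{ithm:menne} and \ref{ithm:rect}. Known facts on convex functions
are recorded in \ref{classical} and \ref{lemma:singular}. The new argument
consists of \ref{lemma:potential} and \ref{thm:convex}.

\begin{miniremark}\label{classical}
The following classical results will be used.
\begin{enumerate}
\item\label{classical:alexandrov}
Suppose $u:\R^k\to\R$ is convex. Its distributional Hessian is a measure with
values in the positive semidefinite matrices. By Alexandrov's theorem, $u$ has
a second order Taylor expansion at $\Leb^k$ almost every point, and the
pointwise Hessian $\nabla^2u$ is the density of the absolutely continuous part
of that measure, see \cite[6.3, 6.4]{EG92}. Consequently, by Whitney
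extension, there are functions $u_1,u_2,\ldots$ of class $2$ on $\R^k$ such
that $\Leb^k$ almost every $x$ satisfies $u(x)=u_i(x)$ for some $i$, see
\cite[Theorem 9]{CZ61} or \cite{Alb94}.
\item\label{classical:brenier}
Suppose $f\ge0$ is a bounded Borel function on $\R^n$ with compact support and
$\int f\ud\Leb^n=\boldsymbol\alpha(n)$. Then there is a convex function
$u:\R^n\to\R$ with
\[
 \Lip u\le1,\qquad\det\nabla^2u\ge f\quad\text{$\Leb^n$ almost everywhere}.
\]
Indeed, Brenier \cite{Bre91} provides a convex potential whose gradient
carries $f\Leb^n$ to Lebesgue measure on $\B(0,1)$. Replacing it by the
supremum of its affine minorants with slope in $\B(0,1)$ keeps this property
and ensures $\Lip u\le1$. By McCann \cite[Theorem 4.4]{McC97}, one has
$\det\nabla^2u=f$ almost everywhere on $\{f>0\}$. See also
\cite[Theorems 2.12 and 4.8]{Vil03}.
\end{enumerate}
\end{miniremark}

\begin{lemma}[Zaj\'\i\v cek \cite{Zaj79}, Alberti \cite{Alb94}]
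\label{lemma:singular}
Suppose $u:\R^n\to\R$ is convex.

Then $\Haus^m$ almost all of $\Sigma(u)$ is covered by countably many $m$
dimensional submanifolds of class $2$.
\end{lemma}

\begin{proof}
If $z\in\Sigma(u)$, the projection of $\partial u(z)$ onto some $n-m$
dimensional coordinate plane has an interior point. Permuting coordinates, it
suffices to cover those $z=(x,y)\in\R^m\times\R^{n-m}$ for which the
projection $P(z)$ of $\partial u(z)$ onto the second factor has an interior
point.

For positive integers $k$ and rational $\eta\in\R^{n-m}$, define convex
functions on $\R^m$ by
\[
 u_{k,\eta}(x)=\min\{u(x,y')-\eta\bullet y':|y'|\le k\}.
\]
If $\eta\in P(x,y)$ and $|y|\le k$, this minimum is attained at $y'=y$. Given
$z=(x,y)$ as above, choose a rational interior point $\eta$ of $P(z)$. Then
choose $k\ge|y|$ so large that $\eta+e_j/k\in P(z)$ for each standard basis
vector $e_j$. It follows that
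\[
 y_j=k\big(u_{k,\eta}(x)-u_{k,\eta+e_j/k}(x)\big)
 \quad\text{for $j=1,\ldots,n-m$}.
\]
Thus $z$ lies on the graph of one of countably many maps $\R^m\to\R^{n-m}$
whose components are differences of convex functions. Such a map is locally
Lipschitzian, so the part of its graph over an $\Leb^m$ null set is $\Haus^m$
null. The conclusion now follows from
\ref{classical}\,(\ref{classical:alexandrov}).
\end{proof}

\begin{lemma}\label{lemma:potential}
Suppose $\mu$ is a Radon measure on $\R^n$ with compact support,
$\mu(\R^n)=1$, and $0<r<\infty$.

Then there is a smooth convex function $v:\R^n\to\R$ such that, for all
$z\in\R^n$,
\begin{gather*}
 |\nabla v(z)|\le1,\qquad r\|D^2v(z)\|+r^2\|D^3v(z)\|\le\Gamma,\\
 \det\nabla^2v(z)\ge(2r)^{-n}\mu(\B(z,r)),
\end{gather*}
where $\Gamma<\infty$ depends only on $n$.
\end{lemma}

\begin{proof}
By Fubini's theorem, $f(x)=(2r)^{-n}\mu(\B(x,2r))$ has integral
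$\boldsymbol\alpha(n)$. Take $u$ as in
\ref{classical}\,(\ref{classical:brenier}). Fix a smooth function
$\varrho\ge0$ with support in $\B(0,1)$ and integral $1$, and let
\[
 \varrho_r(x)=r^{-n}\varrho(x/r),\qquad v=\varrho_r*u.
\]
Then $v$ is smooth and convex. The upper bounds follow from
$\nabla v=\varrho_r*\nabla u$ and $|\nabla u|\le1$.

The singular part of the distributional Hessian of $u$ is positive
semidefinite, so
\[
 \nabla^2v(z)\ge\int\varrho_r(z-x)\nabla^2u(x)\ud\Leb^nx.
\]
On positive semidefinite matrices $\det^{1/n}$ is nondecreasing and concave.
Hence Jensen's inequality gives
\[
 (\det\nabla^2v(z))^{1/n}\ge\int\varrho_r(z-x)f(x)^{1/n}\ud\Leb^nx.
\]
Finally, $f(x)\ge(2r)^{-n}\mu(\B(z,r))$ whenever $|x-z|\le r$.
\end{proof}

\begin{theorem}\label{thm:convex}
Suppose $V$ is as in \ref{situation}, $U=\R^n$, and $\spt\mu$ is compact.

Then there is a convex function $u:\R^n\to\R$ with
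$\mu(\R^n\setminus\Sigma(u))=0$. Moreover,
\[
 \int\theta^{1/m}\ud\mu\le\Gamma\,\mu(\R^n)^{1/m}\,\|\delta V\|(\R^n),
\]
where $\Gamma<\infty$ depends only on $m$ and $n$.
\end{theorem}

\begin{proof}
Both assertions are unaffected when $V$ is multiplied by a positive number, so
assume $\mu(\R^n)=1$. Choose radii $r_i\to0+$ and corresponding functions
$v_i$ as in \ref{lemma:potential} with $v_i(0)=0$. After passing to a
subsequence, the $v_i$ converge locally uniformly to a convex function $u$.
Define
\[
 t_i=S\bullet\nabla^2v_i\ge0,\qquad t=\liminf_{i\to\infty}t_i.
\]
Since $\spt\mu$ is compact, $\delta V$ may be tested with $\nabla v_i$. As
$|\nabla v_i|\le1$, Fatou's lemma yields
\begin{equation}\label{eq:fatou}
 \int t\ud\mu\le\liminf_{i\to\infty}(\delta V)(\nabla v_i)
 \le\|\delta V\|(\R^n)<\infty.
\end{equation}
Hence, at $\mu$ almost every $z$, the set $S(z)$ is an $m$ dimensional plane,
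$0<\theta(z)<\infty$, and $t(z)<\infty$. Fix such a point $z$.

Let $0\le\lambda_{i,1}\le\dots\le\lambda_{i,n}$ be the eigenvalues of
$\nabla^2v_i(z)$. By the minimax principle, $\lambda_{i,m}$ is at most the
largest eigenvalue of the restriction of this quadratic form to $S(z)$. That
restriction is nonnegative with trace $t_i(z)$, so $\lambda_{i,m}\le t_i(z)$.
The lower bound on the determinant therefore implies
\begin{equation}\label{eq:det}
 2^{-n}r_i^{-m}\mu(\B(z,r_i))\le t_i(z)^m\prod_{j=m+1}^n(r_i\lambda_{i,j}).
\end{equation}

The maps $g_i(x)=\nabla v_i(z+r_ix)$ are uniformly bounded together with their
first and second derivatives. Along a subsequence depending on $z$, one has
$t_i(z)\to t(z)$, and the $g_i$ converge with their first derivatives, locally
uniformly, to a map $g$ of class $1$. Let $\kappa_1\le\dots\le\kappa_n$ be the
eigenvalues of $Dg(0)=\lim r_i\nabla^2v_i(z)$. They lie between $0$ and the
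constant $\Delta$ supplied by \ref{lemma:potential}, and \eqref{eq:det} gives
\begin{equation}\label{eq:limit}
 0<2^{-n}\boldsymbol\alpha(m)\theta(z)\le t(z)^m\kappa_{m+1}\cdots\kappa_n
 \le\Delta^{n-m}t(z)^m.
\end{equation}
In particular, $Dg(0)$ has rank at least $n-m$. On the other hand, passing to
the limit in
\[
 v_i(w)\ge v_i(z+r_ix)+g_i(x)\bullet(w-z-r_ix)\quad\text{for $w,x\in\R^n$}
\]
shows that $g(x)\in\partial u(z)$ for every $x$. The affine hull of
$\partial u(z)$ thus contains a translate of the image of $Dg(0)$, and so
$z\in\Sigma(u)$.

The asserted inequality follows by taking $m$th roots in \eqref{eq:limit},
integrating, and using \eqref{eq:fatou}.
\end{proof}

\begin{corollary}\label{cor:cover}
Suppose $V$ is as in \ref{situation} and $q=1+1/m$.

Then $\mu$ almost all of $U$ is covered by countably many $m$ dimensional
submanifolds of $\R^n$ of class $2$. If $\theta\ge1$ holds $\mu$ almost
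everywhere, then every $\zeta:U\to\R$ of class $1$ with compact support
satisfies
\begin{equation}\label{eq:sobolev}
 \int|\zeta|^q\ud\mu\le\Gamma\Big(\int|\zeta|\ud\mu\Big)^{1/m}
 \Big(\int|S\nabla\zeta|\ud\mu+\int|\zeta|\ud\|\delta V\|\Big),
\end{equation}
where $\Gamma$ is as in \ref{thm:convex}.
\end{corollary}

\begin{proof}
First let $\zeta\ge0$. The rectifiable varifold $W$ in $\R^n$ with weight
$\zeta\mu$ has compact support and density $\zeta\theta$. By the product rule,
\begin{gather*}
 (\delta W)(g)=(\delta V)(\zeta g)-\int g\bullet S\nabla\zeta\ud\mu,\\
 \|\delta W\|(\R^n)\le\int|S\nabla\zeta|\ud\mu+\int\zeta\ud\|\delta V\|
 <\infty.
\end{gather*}
Applying \ref{thm:convex} to $W$ and then \ref{lemma:singular}, one covers
$\mu$ almost all of $\{\zeta>0\}$ in the required way. Countably many such
sets exhaust $U$. If $\theta\ge1$, the inequality of \ref{thm:convex} for $W$
implies \eqref{eq:sobolev}. For $\zeta$ of arbitrary sign, apply this to
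$(\zeta^2+\varepsilon^2)^{1/2}-\varepsilon$ and let $\varepsilon\to0+$.
\end{proof}

\begin{remark}
Inequality \eqref{eq:sobolev} is a form of the Sobolev inequality of Allard
\cite[\S7]{All72} and of Michael and Simon \cite{MS73}.
\end{remark}

\section{Locality of the mean curvature}\label{sec:locality}

The proofs of Theorems \ref{ithm:menne} and \ref{ithm:rect} are completed in
\ref{thm:main}. The basic estimate is \ref{lemma:decay}. It determines the
normal part of $\h(V;\cdot)$ in \ref{lemma:normal} and the tangential part in
\ref{lemma:tangential}.

In each of these three proofs a point $a$ is fixed, $B_r$ stands for
$\B(a,r)$, and $r$ is sufficiently small. The letter $\Delta$ denotes finite
numbers which may change from line to line. They may depend on $a$ and on the
fixed data, but not on $r$.

\begin{lemma}\label{lemma:decay}
Suppose $V$ is as in \ref{situation}, $\theta\ge1$ holds $\mu$ almost
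everywhere, and $f:U\to\R$ is of class $2$.

Then $\mu$ almost all $a$ with $f(a)=0$ satisfy, as $r\to0+$,
\[
 \int_{\B(a,r)}|f|\ud\mu=o(r^{m+2}),\qquad
 \int_{\B(a,r)}|S\nabla f|\ud\mu=o(r^{m+1}).
\]
\end{lemma}

\begin{proof}
Let $Z=\{f=0\}$ and $q=1+1/m$. By \ref{facts}, it suffices to consider
$a\in Z$ such that $\mu(B_r)\le\Delta r^m$ and
\[
 \varepsilon(r)=r+r^{-m}(\mu+\|\delta V\|)(B_{4r}\setminus Z)\to0
 \quad\text{as $r\to0+$}.
\]
On $B_{4r}$ one has $|f|\le\Delta r$ and $|\nabla f|+|\nabla^2f|\le\Delta$.
Choose smooth functions $0\le\phi_r\le1$, equal to $1$ on $B_r$ and supported
in $B_{2r}$, with $r|\nabla\phi_r|+r^2|\nabla^2\phi_r|\le\Delta$. Define
\[
 H(r)=r^{-m-2}\int_{B_r}|f|\ud\mu
\]
and, suppressing the dependence on $r$,
\begin{gather*}
 N=H(4r)+\varepsilon(r)>0,\qquad t=r^2N,\\
 G=r^{-m-1}\int\phi_r|S\nabla f|\ud\mu,\qquad
 J=r^{-m}\int|\phi_rf/t|^q\ud\mu.
\end{gather*}
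The next two steps bound $J$ and $G/N$ in terms of each other.

\emph{First,} the function $\zeta=\phi_rf/t$ vanishes on $Z$ and satisfies
\begin{gather*}
 \int|\zeta|\ud\mu\le\Delta r^m,\\
 \int|S\nabla\zeta|\ud\mu+\int|\zeta|\ud\|\delta V\|
 \le t^{-1}r^{m+1}(G+\Delta N)=r^{m-1}(G/N+\Delta).
\end{gather*}
Therefore \eqref{eq:sobolev} gives
\begin{equation}\label{eq:J}
 J\le\Delta(1+G/N).
\end{equation}

\emph{Secondly,} define $F:\R\to\R$ of class $2$ by
\[
 F(0)=F'(0)=0,\qquad F''(s)=(mt)^{-1}(1+|s|/t)^{-q}.
\]
Since $\int_0^\infty F''\ud\Leb^1=1$, one has $|F'|\le1$ and $|F(s)|\le|s|$.
The vector field
\[
 g=\phi_{2r}F'(f)\nabla f-F(f)\nabla\phi_{2r}
\]
is of class $1$, is supported in $B_{4r}$, vanishes on $Z$, and satisfies
$|g|\le\Delta$. Hence $|(\delta V)(g)|\le\Delta r^m\varepsilon(r)$. In
$S\bullet Dg$ the two terms containing $\nabla\phi_{2r}\bullet S\nabla f$
cancel, leaving
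\[
 S\bullet Dg=\phi_{2r}F''(f)|S\nabla f|^2
 +\phi_{2r}F'(f)\,S\bullet\nabla^2f-F(f)\,S\bullet\nabla^2\phi_{2r}.
\]
The second summand is bounded by $\Delta$ and vanishes on $Z$. The third is
bounded by $\Delta r^{-2}|f|$. Integrating, one obtains
\[
 \int_{B_{2r}}F''(f)|S\nabla f|^2\ud\mu\le\Delta r^mN.
\]
As $q\le2$, one has $\phi_r^2\le\phi_r^q$, and the Cauchy--Schwarz inequality
yields
\[
 (r^{m+1}G)^2\le\Delta r^mN\,t\int\phi_r^2(1+|f|/t)^q\ud\mu
 \le\Delta r^{2m+2}N^2(1+J).
\]
Together with \eqref{eq:J} this gives $(G/N)^2\le\Delta(1+G/N)$. Consequently,
\begin{equation}\label{eq:GJ}
 G\le\Delta N,\qquad J\le\Delta.
\end{equation}

\emph{Finally,} H\"older's inequality on $B_r\setminus Z$ and \eqref{eq:GJ}
show
\begin{equation}\label{eq:iteration}
 H(r)\le N\varepsilon(r)^{1-1/q}J^{1/q}
 \le\Delta\,\varepsilon(r)^{1-1/q}\big(H(4r)+\varepsilon(r)\big).
\end{equation}
So there is $r_0>0$ with $B_{4r_0}\subset U$ such that
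$H(r)\le\max\{H(4r),1\}$ for $0<r\le r_0$. Since $H$ is bounded on
$[r_0,4r_0]$, it is bounded on $(0,4r_0]$. Now \eqref{eq:iteration} implies
$H(r)\to0$ as $r\to0+$. Hence $N\to0$, and $G\to0$ by \eqref{eq:GJ}.
\end{proof}

\begin{lemma}\label{lemma:normal}
Suppose $V$ is as in \ref{situation}, $\theta\ge1$ holds $\mu$ almost
everywhere, and $M$ is an $m$ dimensional submanifold of $\R^n$ of class $2$.

Then, for $\mu$ almost all $a\in U\cap M$, the plane $T=S(a)$ equals
$\Tan(M,a)$ and
\begin{gather}
 \int_{\B(a,r)}\big(|S(z)-T|^2+r^{-2}|T^\perp(z-a)|^2\big)\ud\mu z
 =o(r^{m+1}),\label{eq:excess}\\
 T^\perp\h(V;a)=\h(M;a).\label{eq:normal}
\end{gather}
\end{lemma}

\begin{proof}
The assertion is local. One may therefore assume that $U\cap M$ is the common
zero set of functions $f_1,\ldots,f_{n-m}$ of class $2$ on $U$ with linearly
independent gradients. Fix $a\in U\cap M$ such that $T=S(a)=\Tan(M,a)$ and
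such that \ref{facts}\,(\ref{facts:blowup}) and the conclusion of
\ref{lemma:decay} for each $f_j$ hold at $a$.

The vectors $\nabla f_j(a)$ form a basis of $T^\perp$. By Taylor's formula,
$\mu$ almost all $z\in B_r$ thus satisfy
\begin{gather*}
 |T^\perp(z-a)|\le\Delta\sum_j|\nabla f_j(a)\bullet(z-a)|
 \le\Delta\Big(r^2+\sum_j|f_j(z)|\Big),\\
 |S(z)-T|=2^{1/2}|S(z)\circ T^\perp|
 \le\Delta\Big(r+\sum_j|S(z)\nabla f_j(z)|\Big).
\end{gather*}
On $B_r$ one has $|f_j|^2\le\Delta r|f_j|$ and
$|S\nabla f_j|^2\le\Delta|S\nabla f_j|$. Squaring and integrating the two
estimates, one obtains \eqref{eq:excess} from \ref{lemma:decay}.

Next, choose a smooth function $\varphi$ with support in $\B(0,1)$ and
$\int_T\varphi\ud\Haus^m=1$, and let $\varphi_r(z)=\varphi((z-a)/r)$. Then
\[
 r^{-m}(\delta V)(\varphi_r\nabla f_j)
 =r^{-m}\int\nabla\varphi_r\bullet S\nabla f_j\ud\mu
 +r^{-m}\int\varphi_r\,S\bullet\nabla^2f_j\ud\mu.
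\]
Let $r\to0+$. The left hand side tends to
$-\theta(a)\h(V;a)\bullet\nabla f_j(a)$ by \ref{facts}\,(\ref{facts:blowup})
and the continuity of $\nabla f_j$. The first term on the right tends to $0$
by \ref{lemma:decay}. The second tends to $\theta(a)\,T\bullet\nabla^2f_j(a)$
by \eqref{eq:excess}, \ref{facts}\,(\ref{facts:blowup}) and the continuity of
$\nabla^2f_j$. In view of \eqref{eq:hM}, this means
\[
 \h(V;a)\bullet\nabla f_j(a)=\h(M;a)\bullet\nabla f_j(a)
 \quad\text{for $j=1,\ldots,n-m$},
\]
which is \eqref{eq:normal}.
\end{proof}

\begin{remark}\label{remark:santilli}
For $m\ge2$, Santilli \cite[\S4]{San26} proved the decay rates of
\ref{lemma:decay} for the distance to a submanifold of class $2$ and for the
tilt relative to it. His proof also proceeds by truncation, the Sobolev
inequality and iteration. Here the single test field $g$ replaces his analysis
of level sets and of the distance function. Weights such as $F''$ are familiar
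from the theory of equations with measure data initiated by Boccardo and
Gallou\"et \cite{BG89}. For second order rectifiable $V$ and $m\ge2$, identity
\eqref{eq:normal} also follows by applying \cite[\S5]{San26} to linear
functions. For integral varifolds, the decay rate in \eqref{eq:excess} is that
of Brakke \cite[5.7]{Bra78}. It is the starting point of \cite{Men13}, whereas
here it is a consequence of the covering.
\end{remark}

\begin{lemma}\label{lemma:tangential}
Suppose $V$ and $M$ are as in \ref{lemma:normal}.

Then $\mu$ almost all of $U\cap M$ is covered by countably many compact sets
$K\subset U\cap M$ such that each $a\in K$ satisfies
\[
 \theta(b)=\theta(a)\big(1+\h(V;a)\bullet S(a)(b-a)\big)+o(|b-a|)
 \quad\text{as $b\to a$ in $K$}.
\]
\end{lemma}

\begin{proof}
Choose a smooth function $\gamma:\R\to\R$ with $\gamma(s)=0$ for $s\ge1$ and
$\int_{\R^m}\gamma(|x|^2)\ud\Leb^mx=1$. Define the smoothed density ratio
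\[
 A(b,r)=r^{-m}\int\gamma(|z-b|^2/r^2)\ud\mu z
 \quad\text{whenever $\B(b,r)\subset U$}.
\]
Let $E$ be the set of points of $U\cap M$ at which $0<\theta<\infty$ and the
conclusions of \ref{facts}\,(\ref{facts:blowup}) and \ref{lemma:normal} hold.
Fix $a\in E$, let $T=S(a)$, and abbreviate $x=(z-a)/r$.

For $e\in T$ with $|e|\le1$, let $g_e(x)=\gamma(|x-e|^2)x$. With $\gamma$ and
$\gamma'$ evaluated at $|x-e|^2$, one computes
\begin{align*}
 \frac{\mathrm d}{\mathrm dr}A(a+re,r)
 &=-r^{-m-1}\int\big(m\gamma+2\gamma'\,(x-e)\bullet x\big)\ud\mu z\\
 &=-r^{-m}(\delta V)_z(g_e(x))
 -2r^{-m-1}\int\gamma'\,S^\perp(x-e)\bullet S^\perp x\ud\mu z.
\end{align*}
The last integrand vanishes unless $|x|\le2$. In that case, as $T^\perp e=0$,
both $|S^\perp(x-e)|$ and $|S^\perp x|$ are at most $3|S-T|+|T^\perp x|$. So
the last term tends to $0$ as $r\to0+$ by \eqref{eq:excess}. By
\ref{facts}\,(\ref{facts:blowup}) and symmetry, the preceding term tends to
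\[
 \theta(a)\,\h(V;a)\bullet\int_Tg_e\ud\Haus^m=\theta(a)\,\h(V;a)\bullet e.
\]
Both limits are uniform in $e$. Also $A(a+re,r)\to\theta(a)$ by
\ref{facts}\,(\ref{facts:blowup}). Integration in $r$ therefore gives
\begin{equation}\label{eq:moving}
 A(a+re,r)=\theta(a)\big(1+r\,\h(V;a)\bullet e\big)+o(r),
\end{equation}
uniformly for $e\in T$ with $|e|\le1$.

Now let $b\in M$ be close to $a$, $b\ne a$, and put
\[
 r=|b-a|,\qquad e=T(b-a)/r,\qquad w=T^\perp(b-a)/r.
\]
Then $(z-b)/r=x-e-w$, and $|w|\le\Delta r$ because $M$ is of class $2$. Hence
\[
 \big||x-e-w|^2-|x-e|^2\big|=\big||w|^2-2w\bullet T^\perp x\big|
 \le\Delta r^2+|T^\perp x|^2.
\]
Since $\gamma$ is Lipschitzian on $[0,\infty)$, integration over $B_{2r}$ and
\eqref{eq:excess} show $A(b,r)-A(a+re,r)=o(r)$. Thus \eqref{eq:moving} implies
\begin{equation}\label{eq:onM}
 A(b,|b-a|)=\theta(a)\big(1+\h(V;a)\bullet T(b-a)\big)+o(|b-a|)
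\end{equation}
as $b\to a$ in $M$.

On the other hand, \eqref{eq:moving} with $e=0$ holds at every point of $E$.
That is,
\[
 r^{-1}|A(b,r)-\theta(b)|\to0\quad\text{as $r\to0+$, for each $b\in E$}.
\]
The suprema of these quotients over $0<r<1/i$ are $\mu$ measurable functions
of $b$, since $A$ is continuous. By Egoroff's theorem, $\mu$ almost all of $E$
is covered by countably many compact sets $K\subset E$ on which the
convergence is uniform. For $a\in K$ one then has
$\theta(b)=A(b,|b-a|)+o(|b-a|)$ as $b\to a$ in $K$, and \eqref{eq:onM} gives
the conclusion.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose $V$ is as in \ref{situation} and $\theta\ge1$ holds $\|V\|$ almost
everywhere.

Then $\|V\|$ almost all of $U$ is covered by countably many $m$ dimensional
submanifolds of $\R^n$ of class $2$, and every $m$ dimensional submanifold $M$
of class $2$ satisfies
\[
 \h(V;a)=\h(M;a)+\theta(a)^{-1}\ap\nabla\theta(a)
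 \quad\text{at $\|V\|$ almost every $a\in U\cap M$}.
\]
If $V$ is integral, then $\h(V;a)=\h(M;a)$ at $\|V\|$ almost every
$a\in U\cap M$.
\end{theorem}

\begin{proof}
The covering was obtained in \ref{cor:cover}. Given $M$, let $K$ be one of the
sets from \ref{lemma:tangential}. By \ref{facts}\,(\ref{facts:density}), the
expansion in that lemma shows
\[
 \ap\nabla\theta(a)=\theta(a)\,S(a)\h(V;a)
 \quad\text{for $\mu$ almost all $a\in K$}.
\]
Together with \eqref{eq:normal}, this proves the formula for $\h(V;a)$.

Suppose now that $V$ is integral, and let $Z$ be the Borel set of points of
$K$ at which $\theta$ is a positive integer. Then $\mu(K\setminus Z)=0$. By
\ref{lemma:tangential}, the function $\theta|Z$ is continuous, hence locally
constant. For $a\in Z$ the expansion thus reduces to
\[
 \big(S(a)\h(V;a)\big)\bullet(b-a)=o(|b-a|)\quad\text{as $b\to a$ in $Z$}.
\]
So $S(a)\h(V;a)$ is orthogonal to $\Tan(Z,a)$. For $\mu$ almost all $a\in Z$
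this cone contains $S(a)$ by \ref{facts}\,(\ref{facts:density}). Therefore
$S(a)\h(V;a)=0$, and \eqref{eq:normal} gives $\h(V;a)=\h(M;a)$.
\end{proof}

\begin{remark}
In particular, the generalised mean curvature of an integral varifold of
locally bounded first variation is almost everywhere perpendicular to its
tangent plane. This is Brakke's theorem \cite[5.8]{Bra78}, which has not been
used above.
\end{remark}

\end{document}
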